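\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\psum}{\sideset{}{'}\sum}
\DeclareMathOperator{\dom}{dom}

\begin{document}

\title[Index one and global regularity]{Diederich--Forn\ae ss index one implies global regularity: a proof via H\"ormander's estimate}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Liu and Straube proved that on a smooth bounded pseudoconvex domain in $\mathbb{C}^{n}$ with Diederich--Forn\ae ss index $1$, the $\dbar$--Neumann operator $N_{q}$ and the Bergman projection $P_{q-1}$ satisfy Sobolev estimates, provided the $q$--sums of the Levi eigenvalues are comparable. We give a short proof, based on integration by parts and one application of H\"ormander's $L^{2}$ estimate. The proof does not use comparability, so index $1$ implies regularity in all dimensions and at all form levels.
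\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Every bounded pseudoconvex domain $\Omega\subset\mathbb{C}^{n}$ with $C^{\infty}$ boundary has a smooth defining function $\rho$ for which $-(-\rho)^{\eta}$ is plurisubharmonic in $\Omega$ near $b\Omega$, for some $\eta\in(0,1)$ (\cite{DF77}). The Diederich--Forn\ae ss index $DF(\Omega)$ is the supremum of the exponents that occur as $\rho$ varies.

Two classes of domains suggest a link between this number and Sobolev estimates for the Bergman projections $P_{q}$ and the $\dbar$--Neumann operators $N_{q}$. If some defining function is plurisubharmonic at the boundary, then the index is one (\cite{FH08}) and the estimates hold (\cite{BS91}). On the worm domains, the index is smaller than one (\cite{Liu19} gives its value) and regularity fails (\cite{Barrett92,Christ96}).

\smallskip

Kohn (\cite{Kohn99}) deduced regularity from index one together with a bound on how fast the defining functions degenerate as $\eta\to1$. His result was refined by Harrington (\cite{Harrington11}) and by Pinton and Zampieri (\cite{PZ14}). With no such bound, Berndtsson and Charpentier (\cite{BC00}) obtained estimates in $W^{s}$ for $s<DF(\Omega)/2$. Following work of Liu (\cite{Liu22}), Liu and Straube (\cite{LS}) showed that index one gives estimates of all orders if sums of eigenvalues of the Levi form are comparable. Gupta and Straube (\cite{GS25}) proved an analogue on the boundary, and they record the conjecture that index one alone suffices.

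\smallskip

Our purpose is to give a simpler proof of the theorem of Liu and Straube. The Levi eigenvalues play no role in it, so it also proves the conjecture for $P_{q}$ and $N_{q}$.

\begin{theorem}\label{main}
Suppose $\Omega\subset\mathbb{C}^{n}$ is bounded and pseudoconvex, with $C^{\infty}$ boundary.
\begin{enumerate}
\item[(i)] If $k$ is a positive integer and $DF(\Omega)>2k/(2k+1)$, then $P_{q}$ is bounded on $W^{s}_{(0,q)}(\Omega)$ for $0\le s\le k$ and $0\le q\le n$.
\item[(ii)] If $DF(\Omega)=1$, then $P_{q-1}$ and $N_{q}$ are bounded on $W^{s}$ for all $s\ge0$ and $1\le q\le n$.
\end{enumerate}
\end{theorem}

Part (ii) contains the main theorem of \cite{LS}:

\begin{corollary}[Liu--Straube]
Let $\Omega$ be as above, with $DF(\Omega)=1$ and with comparable $q_{0}$--sums of Levi eigenvalues for some $q_{0}\in\{1,\dots,n-1\}$. Then $P_{q-1}$ and $N_{q}$ are bounded on $W^{s}$ for all $s\ge0$ and $q_{0}\le q\le n$.
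\end{corollary}

\emph{Remark:} By (ii) and \cite{Bell81}, a biholomorphism between smooth bounded pseudoconvex domains extends smoothly to the closures if one of them has index one. The other then has index one as well. For $n=2$ this was observed in \cite{LS}.

\smallskip

Here is the argument for $q=0$, modulo error terms. Let $m=2k$, let $L$ be a $(1,0)$ vector field with $L\rho=1$ near $b\Omega$, and put $f=P_{0}u$. The $W^{k}$ norm of $f$ is equivalent to the norm of $F=L^{m}f$ in $L^{2}(\rho^{m}dV)$. Since $u-f$ is orthogonal to holomorphic functions, $m$ integrations by parts show that $L^{m}(u-f)$ is orthogonal to them in $L^{2}(\rho^{m}dV)$. So the holomorphic part of $F$ in this space is controlled by $u$. The remaining part is the minimal solution of $\dbar a=\dbar F$, and $\dbar F\approx-mF\theta$, where $\theta$ is the complex Hessian of $\rho$ contracted with $L$. If $-(-\rho)^{\eta}$ is plurisubharmonic, the Cauchy--Schwarz inequality gives $|\theta|^{2}\le(1-\eta)/\eta$ in the metric $i\partial\dbar(-\log(-\rho))$. By H\"ormander's estimate, the norm of the minimal solution is at most $\sqrt{m(1-\eta)/\eta}$ times that of $F$. It can be absorbed when $\eta>m/(m+1)$.

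On complex tangential vectors, $\theta$ is a D'Angelo form. In \cite{LS} this form is measured in the Euclidean metric, and that is where comparability is needed. The proof there uses the Liu--Yum description of the index, maximal estimates, subelliptic multipliers, and the elliptic regularization and double induction of \cite{Straube08}. None of these is needed here, and no constant has to be tracked as $\eta\to1$.

Several of our ingredients have earlier sources. Using $L^{2}$ estimates for $\dbar$, weighted by a power of $-\rho$, to study the unweighted projection is the idea of \cite{BC00}. The integration by parts is a version for forms of Bell's operator (\cite{Bell81}). The use of semidefiniteness to control the mixed terms of the Hessian, the treatment of barred and complex tangential derivatives as errors, and the exhaustion by strictly pseudoconvex domains go back to \cite{BS91}; compare also \cite{Kohn99,Harrington11}. Weighted norms for harmonic functions and the decomposition by means of $\Delta^{2}$ are familiar from \cite{Bell82,Ligocka86}.

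\smallskip

Section \ref{pre} states the four classical results that we quote and proves three lemmas that do not involve pseudoconvexity. The index enters in section \ref{index}, where we prove the main estimate. Theorem \ref{main} is deduced in section \ref{proof}.

\section{Notation and Preliminaries}\label{pre}

We write forms as $w=\sum'_{J}w_{J}\,d\bar z_{J}$, with $|w|^{2}=\sum'_{J}|w_{J}|^{2}$, as in \cite{Straube10}. Vector fields and the Laplacian $\Delta$ act on these Euclidean coefficients. We put $\partial_{j}=\partial/\partial z_{j}$ and $\partial_{\bar j}=\partial/\partial\bar z_{j}$, and $\partial^{\alpha}$ is a derivative in the real coordinates. For a real function $\varphi$ and $\xi,\zeta\in\mathbb{C}^{n}$, identified with $(1,0)$ vectors, let
\[
H_{\varphi}(\xi,\zeta)=\sum_{j,l}(\partial_{j}\partial_{\bar l}\varphi)\,\xi_{j}\overline{\zeta_{l}}\;,\qquad H_{\varphi}(\xi)=H_{\varphi}(\xi,\xi)\;.
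\]
For a $(0,p)$--form $w$ and a $(p-1)$--tuple $K$, let $w^{K}=(w_{1K},\dots,w_{nK})$. The formal adjoint of $\dbar$ is $\vartheta w=-\sum'_{K}\sum_{j}\partial_{j}w_{jK}\,d\bar z_{K}$, and $\dbar\vartheta+\vartheta\dbar=-\Delta/4$. Forms of degree less than $0$ or greater than $n$ are zero.

\smallskip

We quote the following results. In each, $D$ is a smooth bounded pseudoconvex domain.

\smallskip

(A) (H\"ormander \cite{Hormander65}; in this form \cite{Demailly82}, Th\'eor\`eme 4.1.) Let $\varphi\in C^{\infty}(D)$ be strictly plurisubharmonic. Let $\beta$ be a $\dbar$--closed $(0,q+1)$--form and $B\ge0$ a function, both in $L^{2}(e^{-\varphi}dV)$. Suppose that at each point $|\langle\beta,w\rangle|^{2}\le B^{2}\sum'_{K}H_{\varphi}(w^{K})$ for all $(0,q+1)$--covectors $w$. Then $\dbar a=\beta$ has a solution with $\int_{D}|a|^{2}e^{-\varphi}\le\int_{D}B^{2}e^{-\varphi}$.

\smallskip

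(B) (Kohn; see \cite{FK72}.) If $D$ is strictly pseudoconvex, $q<n$, and $u\in C^{\infty}_{(0,q)}(\overline{D})$, then $u-P_{q}u=\dbar^{*}w$, where $w=N_{q+1}\dbar u$ is smooth on $\overline{D}$.

\smallskip

(C) (The Dirichlet problem; see \cite{LM72}.) For integers $k\ge1$, the maps $\Delta:W^{k}\cap W^{1}_{0}\to W^{k-2}$ and $\Delta^{2}:W^{k+2}\cap W^{2}_{0}\to W^{k-2}$ are isomorphisms. The bounds are uniform under small smooth perturbations of $D$.

\smallskip

(D) (Boas--Straube \cite{BS90}; \cite{Straube10}, Theorem 5.5.) Let $1\le q\le n$. If $P_{q-1}$, $P_{q}$, and $P_{q+1}$ are bounded on $W^{s}$ for all $s\ge0$, then so is $N_{q}$.

\smallskip

From now on, $k\ge1$ is a fixed integer and $m=2k$. Let $\rho\in C^{\infty}(\overline{\Omega})$ be a defining function. Let $\chi:\overline{\Omega}\to[0,1]$ be smooth, equal to $1$ near $b\Omega$, and supported where $d\rho\ne0$. Both will be chosen in section \ref{index}. Set
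\begin{equation}\label{L}
L=\sum_{j}L^{j}\partial_{j}\;,\qquad L^{j}=\frac{\chi\,\partial_{\bar j}\rho}{\sum_{l}|\partial_{l}\rho|^{2}}\;,\qquad\text{so that}\quad L\rho=\chi\;.
\end{equation}
Take $t_{0}>0$ small, with $\chi=1$ on the collar $U=\{\rho>-2t_{0}\}$. We work on the domains
\[
D=\Omega_{t}=\{r<0\}\;,\qquad r=\rho+t\;,\qquad 0<t<t_{0}\;.
\]
Constants, including those implied by $\lesssim$, may depend on $k$, $\rho$, and $\chi$, but not on $t$ or on the forms being estimated. The symbol $\cO_{l}(\cdot)$ denotes a linear differential operator of order at most $l$ whose coefficients are bounded in $C^{\infty}(\overline{D})$ uniformly in $t$. Since $|r|\ge t_{0}$ off $U$, a fixed smooth function that vanishes on $U$ can be divided by $r$ with such uniform bounds. An example is $\sigma=(1-\chi)/r$.

With $\|\cdot\|$ the norm of $L^{2}(D)$, define for integers $l,i\ge0$
\[
\|g\|_{l,i}^{2}=\sum_{|\alpha|\le l}\|r^{i}\partial^{\alpha}g\|^{2}\;,\qquad\|g\|_{l}=\|g\|_{l,0}\;.
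\]
The first lemma collects standard properties of these norms.

\begin{lemma}\label{norms}
For $g\in C^{\infty}(\overline{D})$ and $\varepsilon>0$,
\begin{gather}
\|g\|_{l,i}\lesssim\|g\|_{l+1,i+1}\;,\label{hardy}\\
\|g\|_{m-1,k}\le\varepsilon\|g\|_{m,k}+C_{\varepsilon}\|g\|\;,\label{interp}\\
\|g\|_{k}\lesssim\|g\|_{m,k}\lesssim\|g\|_{k}+\|\Delta g\|_{m-2,k}\;,\label{equiv}\\
\|rg\|_{m,k}+\|g\|_{m-1,k}\lesssim\|\Delta(rg)\|_{m-2,k}\;.\label{dirichlet}
\end{gather}
\end{lemma}

\begin{proof}
We have $r^{2i}=L(r^{2i+1})/(2i+1)+\sigma r^{2i+1}$. Multiplying by $|g|^{2}$ and integrating by parts gives $\|r^{i}g\|^{2}\lesssim\|r^{i}g\|\,\|g\|_{1,i+1}$. Applied to derivatives of $g$, this is \eqref{hardy}.

Integration by parts and \eqref{hardy} give
\[
\|r^{k}\nabla g\|^{2}\lesssim\|r^{k}g\|\big(\|r^{k}\Delta g\|+\|r^{k-1}\nabla g\|\big)\lesssim\|g\|_{0,k}\|g\|_{2,k}\;.
\]
Hence $\|g\|_{l,k}^{2}\lesssim\|g\|_{l-1,k}\|g\|_{l+1,k}$ for $l\ge1$. By induction, $\|g\|_{l,k}\le\varepsilon\|g\|_{l+1,k}+C_{\varepsilon}\|g\|_{0,k}$, which gives \eqref{interp}.

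The first inequality in \eqref{equiv} follows from \eqref{hardy}. For the second, let $1\le i\le k$ and integrate $r^{2i}$ against the identity
\[
|\nabla^{2}G|^{2}-|\Delta G|^{2}=\sum_{\mu,\nu}\big(G_{x_{\nu}}\overline{G}_{x_{\mu}x_{\nu}}-G_{x_{\mu}}\overline{G}_{x_{\nu}x_{\nu}}\big)_{x_{\mu}}\;.
\]
The right hand side contributes $O(\|r^{i-1}\nabla G\|\,\|r^{i}\nabla^{2}G\|)$, so that $\|r^{i}\nabla^{2}G\|\lesssim\|r^{i-1}\nabla G\|+\|r^{i}\Delta G\|$. Take $G=\partial^{\alpha}g$ with $|\alpha|=k+i-2$ and use \eqref{hardy} on the last term. This yields
\[
\|g\|_{k+i,i}\lesssim\|g\|_{k+i-1,i-1}+\|\Delta g\|_{m-2,k}\;,
\]
and these $k$ inequalities combine to \eqref{equiv}.

For \eqref{dirichlet}, put $G=rg$. In collar coordinates $(x,r)$ we have $g(x,r)=\int_{0}^{1}(\partial G/\partial r)(x,sr)\,ds$. Differentiating and using Minkowski's inequality, with $\int_{0}^{1}s^{-1/2}ds<\infty$, gives Hardy's inequality $\|g\|_{k-1}\lesssim\|G\|_{k}$. By (C),
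\[
\|G\|_{k}\lesssim\|\Delta G\|_{W^{k-2}}\lesssim\|\Delta G\|_{m-2,k}\;.
\]
The last step is \eqref{hardy} if $k\ge2$, and the dual of Hardy's inequality if $k=1$. With \eqref{equiv}, this bounds $\|G\|_{m,k}$ and $\|g\|_{k-1}$ by $\|\Delta G\|_{m-2,k}$. Finally, $r\partial^{\alpha}g=\partial^{\alpha}G+\cO_{|\alpha|-1}(g)$ and \eqref{hardy} give
\[
\|g\|_{k+i-1,i}\lesssim\|G\|_{m,k}+\|g\|_{k+i-2,i-1}\;,\qquad1\le i\le k\;.
\]
Thus $\|g\|_{m-1,k}\lesssim\|G\|_{m,k}+\|g\|_{k-1}$, and \eqref{dirichlet} follows.
\end{proof}

Let $\iota w=\sum'_{K}\sum_{j}(\partial_{j}r)w_{jK}\,d\bar z_{K}$. A form $w$ that is smooth on $\overline{D}$ belongs to $\dom(\dbar^{*})$ exactly when $\iota w=rb$ for a smooth form $b$. Call a smooth vector field on $\overline{\Omega}$ \emph{benign} if it is of type $(0,1)$, or if it is of type $(1,0)$ and annihilates $\rho$ on $U$. The next lemma adapts well known estimates (\cite{BS91}; \cite{Straube10}, Lemmas 2.12 and 5.6) to our norms.

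\begin{lemma}\label{benign}
Fix a benign field $Y$. If $v\in C^{\infty}_{(0,q)}(\overline{D})$ satisfies $\vartheta v=0$ and $\iota v=rb$ with $b$ smooth, then
\[
\|b\|_{m-1,k}^{2}+\|Yv\|_{m-1,k}^{2}\lesssim\|\dbar v\|_{m-1,k}^{2}+\|v\|_{m,k}\|v\|_{m-1,k}\;.
\]
\end{lemma}

\begin{proof}
Denote the right hand side by $M^{2}$. Since $\Delta(\iota v)=-4\iota\vartheta\dbar v+\cO_{1}(v)$, estimate \eqref{dirichlet} gives
\begin{equation}\label{normal}
\|\iota v\|_{m,k}+\|b\|_{m-1,k}\lesssim M\;.
\end{equation}

Let $g=\partial^{\alpha}v$ with $|\alpha|\le m-1$, so that $\vartheta g=0$. Multiply the identity
\[
\sum_{j}|\partial_{\bar j}g|^{2}=|\dbar g|^{2}+\psum_{K}\sum_{j,l}\partial_{\bar l}g_{jK}\,\overline{\partial_{\bar j}g_{lK}}
\]
by $r^{m}$ and integrate the last term by parts twice. There are no boundary terms, as $m\ge2$. Using $\vartheta g=0$, we find
\begin{align*}
\sum_{j}\|r^{k}\partial_{\bar j}g\|^{2}&=\|r^{k}\dbar g\|^{2}+\psum_{K}\int_{D}H_{r^{m}}(g^{K})\\
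&\lesssim\|r^{k}\dbar g\|^{2}+\|r^{k-1}\iota g\|^{2}+\|r^{k-1}g\|\,\|r^{k}g\|\;.
\end{align*}
Because $\iota g=\partial^{\alpha}(\iota v)+\cO_{m-2}(v)$, this is $\lesssim M^{2}$ by \eqref{hardy} and \eqref{normal}. That settles fields of type $(0,1)$.

If $Y$ is of type $(1,0)$, then $(Yr)/r$ is uniformly bounded. In $L^{2}(r^{m}dV)$, the formal adjoints of $Y$ and $\overline{Y}$ are therefore $-\overline{Y}$ and $-Y$, up to bounded functions. As $[Y,\overline{Y}]$ has order one,
\[
\|r^{k}Yg\|^{2}=\|r^{k}\overline{Y}g\|^{2}+O\big(\|g\|_{1,k}\|g\|_{0,k}\big)\lesssim M^{2}\;.\qedhere
\]
\end{proof}

The third lemma turns orthogonality to the $\dbar$--closed forms in $L^{2}(D)$ into orthogonality in $L^{2}(r^{m}dV)$. Recall that the range of $\dbar^{*}$ lies in its kernel, hence in its domain.

\begin{lemma}\label{bell}
Let $w\in C^{\infty}_{(0,q+1)}(\overline{D})\cap\dom(\dbar^{*})$, put $v=\vartheta w$, and write $\iota v=rb$. There is a form
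\[
V=L^{m}v+\cO_{m-1}(v,b)
\]
such that $(r^{k}V,r^{k}g)=0$ for every $\dbar$--closed $(0,q)$--form $g$ with $r^{k}g\in L^{2}(D)$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be exterior multiplication by $\sum_{j}L^{j}d\bar z_{j}$. On forms of every degree, the definitions give
\[
\iota^{2}=0\;,\qquad\iota\vartheta+\vartheta\iota=0\;,\qquad\iota\Lambda+\Lambda\iota=\chi\;,\qquad[\vartheta,r]=-\iota\;.
\]
Set $A=\vartheta\Lambda+\Lambda\vartheta$. Then $A=-L+\cO_{0}$, and the relations above show that $[\iota,A]=[\chi,\vartheta]$. This commutator has order zero and vanishes on $U$. The operator
\[
E=\vartheta\circ(r\Lambda)+(r\Lambda)\circ\vartheta=rA-\chi+\Lambda\iota
\]
commutes with $\vartheta$, because $\vartheta^{2}=0$.

Suppose $y$ and $e$ are smooth forms with $\iota y=re$. Then $\iota e=0$, so $\iota\Lambda e=\chi e$. Using this and $[A,r]=-\chi$, we obtain for $j\ge1$
\begin{align*}
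(E+j)(r^{j-1}y)&=r^{j}y'\;,&y'&=Ay+j\sigma y+\Lambda e\;,\\
\iota y'&=re'\;,&e'&=Ae+j\sigma e+r^{-1}[\chi,\vartheta]y\;.
\end{align*}
So the step can be repeated with $(y',e')$ in place of $(y,e)$. After the steps $1,\dots,j$, the pair has the form $\big((-L)^{j}y+\cO_{j-1}(y,e),\,\cO_{j}(y,e)\big)$. Since $m$ is even, $\Phi=(E+m)\cdots(E+1)$ satisfies
\[
\Phi y=r^{m}\big(L^{m}y+\cO_{m-1}(y,e)\big)\;.
\]
In particular $\Phi v=r^{m}V$, with $V$ of the stated form, and $\Phi w=r^{m}W$, with $W$ smooth on $\overline{D}$. As $\Phi$ commutes with $\vartheta$, we have $r^{m}V=\vartheta(r^{m}W)$.

Choose $\zeta_{\varepsilon}\in C^{\infty}_{0}(D)$ with values in $[0,1]$, equal to $1$ where $|r|\ge\varepsilon$, and with $|\nabla\zeta_{\varepsilon}|\lesssim1/\varepsilon$. For $g$ as in the lemma,
\[
0=\big(\vartheta(\zeta_{\varepsilon}r^{m}W),g\big)=(\zeta_{\varepsilon}r^{k}V,r^{k}g)+O\Big(\int_{\{|r|<\varepsilon\}}|r|^{m-1}|W|\,|g|\Big)\;.
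\]
The last integral tends to $0$ with $\varepsilon$, because $m-1\ge k$.
\end{proof}

\section{Diederich--Forn\ae ss index and a weighted estimate}\label{index}

Assume that $DF(\Omega)>m/(m+1)$. We can then fix $\eta\in(0,DF(\Omega))$ and $\kappa\in(0,1)$ with
\begin{equation}\label{kappa}
m(1-\eta)/\eta<\kappa^{2}\;.
\end{equation}
The hypothesis on the index is used only in the following pointwise lemma.

\begin{lemma}\label{CS}
One can choose $\rho$, $\chi$, and $c>0$ so that for $0<t<t_{0}$, the domain $D=\Omega_{t}$ is strictly pseudoconvex, and $\varphi=-m\log(-r)$ satisfies on $D$
\begin{equation}\label{key}
H_{\varphi}(\xi)\ge c|\xi|^{2}\;,\qquad m^{2}|H_{\rho}(L,\xi)|^{2}\le\kappa^{2}H_{\varphi}(\xi)\;,\qquad\xi\in\mathbb{C}^{n}\;.
\end{equation}
\end{lemma}

\begin{proof}
We begin with a standard normalization. Take $\eta'\in(\eta,1)$ and a defining function $\rho_{0}$ such that $-(-\rho_{0})^{\eta'}$ is plurisubharmonic near $b\Omega$. Compose $-(-\rho_{0})^{\eta'}$ with a smooth convex nondecreasing function that is the identity near $0$ and is constant to the left of a small negative number. This changes $\rho_{0}$ only away from $b\Omega$, and makes $-(-\rho_{0})^{\eta'}$ plurisubharmonic on all of $\Omega$. For $\psi_{0}=-\log(-\rho_{0})$, that means $H_{\psi_{0}}(\xi)\ge\eta'|\partial\psi_{0}(\xi)|^{2}$. Put $\rho=e^{-\tau|z|^{2}}\rho_{0}$ and $\psi=-\log(-\rho)=\psi_{0}+\tau|z|^{2}$. With $C$ independent of $\tau$,
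\[
\eta|\partial\psi(\xi)|^{2}\le\eta'|\partial\psi_{0}(\xi)|^{2}+C\tau^{2}|\xi|^{2}\le H_{\psi}(\xi)-(\tau-C\tau^{2})|\xi|^{2}\;.
\]
Fix $\tau>0$ with $c=\tau-C\tau^{2}>0$. In terms of $\rho$, the inequality reads
\[
H_{\rho}(\xi)+(1-\eta)\frac{|\partial\rho(\xi)|^{2}}{|\rho|}\ge c|\rho|\,|\xi|^{2}\qquad\text{on }\Omega\;.
\]
In particular, $\Omega_{t}$ is strictly pseudoconvex for small $t>0$. By \eqref{kappa}, we can take $\chi$ supported so close to $b\Omega$ that
\begin{equation}\label{chi}
|\rho\,H_{\rho}(L)|+(1-\eta)/\eta\le\kappa^{2}/m\qquad\text{on }\Omega\;.
\end{equation}

On $D$ we have $|r|\le|\rho|$. Hence the Hermitian form
\[
Q(\xi,\zeta)=H_{\rho}(\xi,\zeta)+(1-\eta)\frac{\partial\rho(\xi)\,\overline{\partial\rho(\zeta)}}{|r|}
\]
satisfies $Q(\xi,\xi)\ge c|r|\,|\xi|^{2}$. Also,
\begin{equation}\label{hess}
\frac{1}{m}H_{\varphi}(\xi)=\frac{Q(\xi,\xi)}{|r|}+\eta\,\frac{|\partial\rho(\xi)|^{2}}{r^{2}}\;.
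\end{equation}
This gives the first inequality in \eqref{key}. For the second, apply the Cauchy--Schwarz inequality to $Q$, and then in $\mathbb{R}^{2}$, using \eqref{hess}:
\begin{align*}
|H_{\rho}(L,\xi)|^{2}&\le\Big(Q(L,L)^{1/2}Q(\xi,\xi)^{1/2}+(1-\eta)\frac{|\partial\rho(\xi)|}{|r|}\Big)^{2}\\
&\le\Big(|r|\,Q(L,L)+\frac{(1-\eta)^{2}}{\eta}\Big)\frac{H_{\varphi}(\xi)}{m}\;.
\end{align*}
Since $|r|\,Q(L,L)\le|\rho\,H_{\rho}(L)|+(1-\eta)$, the factor in parentheses is at most $\kappa^{2}/m$, by \eqref{chi}.
\end{proof}

We keep this choice of $\rho$ and $\chi$, and denote by $P^{t}_{q}$ the Bergman projection of $D=\Omega_{t}$.

\begin{proposition}\label{weighted}
For $0\le q\le n-1$ and $u\in C^{\infty}_{(0,q)}(\overline{D})$,
\[
\|P^{t}_{q}u\|_{m,k}\le C\|u\|_{m,k}\;,
\]
with $C$ independent of $t\in(0,t_{0})$.
\end{proposition}

\begin{proof}
Put $f=P^{t}_{q}u$ and $v=u-f$. By (B), these forms are smooth on $\overline{D}$, and Lemmas \ref{benign} and \ref{bell} apply to $v$. Write $\iota v=rb$, and set
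\[
F=L^{m}f\;,\qquad\cE=\|u\|_{m,k}+\|v\|_{m,k}^{1/2}\|v\|_{m-1,k}^{1/2}\;.
\]
Since $\dbar v=\dbar u$, Lemma \ref{benign} shows that for each fixed benign field $Y$,
\begin{equation}\label{errors}
\|v\|_{m-1,k}+\|f\|_{m-1,k}+\|b\|_{m-1,k}+\|Yf\|_{m-1,k}\lesssim\cE\;.
\end{equation}
We will show that $\|r^{k}F\|\lesssim\cE$.

\smallskip

First we compute $\dbar F$. Let $\theta=\sum_{l}\theta_{l}\,d\bar z_{l}$, where $\theta_{l}=\sum_{j}L^{j}\partial_{j}\partial_{\bar l}\rho$. The $(1,0)$ fields $Z_{l}=[\partial_{\bar l},L]+\theta_{l}L$ are benign, because $Z_{l}\rho=\partial_{\bar l}\chi-\theta_{l}+\theta_{l}\chi$ vanishes on $U$. Moreover,
\[
[\partial_{\bar l},L^{m}]=-m\theta_{l}L^{m}+mL^{m-1}Z_{l}+\cO_{m-1}\;.
\]
As $\dbar f=0$, it follows from \eqref{errors} that
\[
\dbar F=-m\,\theta\wedge F+S\;,\qquad\|r^{k}S\|\lesssim\cE\;.
\]
For a $(0,q+1)$--covector $w$ we have $\langle\theta\wedge F,w\rangle=\sum'_{K}F_{K}H_{\rho}(L,w^{K})$ and $|w|^{2}\le\sum'_{K}|w^{K}|^{2}$. So \eqref{key} gives
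\[
|\langle\dbar F,w\rangle|\le\big(\kappa|F|+c^{-1/2}|S|\big)\Big(\psum_{K}H_{\varphi}(w^{K})\Big)^{1/2}\;.
\]
Now $e^{-\varphi}=r^{2k}$. By (A), there is a form $a$ with
\begin{equation}\label{solution}
\dbar a=\dbar F\;,\qquad\|r^{k}a\|\le\kappa\|r^{k}F\|+C\cE\;.
\end{equation}

\smallskip

Next, take $V$ from Lemma \ref{bell} and put $R=F+V$. Then $R=L^{m}u+\cO_{m-1}(v,b)$, so $\|r^{k}R\|\lesssim\cE$ by \eqref{errors}. In the decomposition
\[
R-a=V+(F-a)\;,
\]
the form $F-a$ is $\dbar$--closed, hence orthogonal to $V$ in $L^{2}(r^{m}dV)$. Therefore $\|r^{k}V\|\le\|r^{k}(R-a)\|$, and \eqref{solution} gives
\[
\|r^{k}F\|\le\|r^{k}R\|+\|r^{k}V\|\le2\|r^{k}R\|+\|r^{k}a\|\le\kappa\|r^{k}F\|+C\cE\;.
\]
Since $\kappa<1$, we conclude that $\|r^{k}F\|\lesssim\cE$.

\smallskip

Finally, write $\partial_{j}=(\partial_{j}\rho)L+Y_{j}$. The fields $Y_{j}$ and $\partial_{\bar j}$ are benign. Up to $\cO_{m-1}(f)$, every derivative of $f$ of order $m$ is thus a sum of a smooth multiple of $F$ and of terms $\cO_{m-1}(Y_{j}f)$ and $\cO_{m-1}(\partial_{\bar j}f)$. By \eqref{errors}, $\|f\|_{m,k}\lesssim\cE$, and so $\|v\|_{m,k}\lesssim\cE$. By the definition of $\cE$, this implies $\|v\|_{m,k}\lesssim\|u\|_{m,k}+\|v\|_{m-1,k}$. Now \eqref{interp} gives $\|v\|_{m,k}\lesssim\|u\|_{m,k}+\|v\|$. Since $\|v\|\le\|u\|\lesssim\|u\|_{m,k}$ by \eqref{equiv}, the proposition follows.
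\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (ii) follows from (i), applied for every $k$, and (D). In (i), we may assume $q<n$, since $P_{n}$ is the identity. By interpolation, it is enough to treat $s=k$.

\smallskip

Suppose first that $h\in W^{k}_{(0,q)}(\Omega)$ has harmonic coefficients. Then $h$ is smooth on $\overline{\Omega_{t}}$. Put $f_{t}=P^{t}_{q}h$. Proposition \ref{weighted} and the two inequalities in \eqref{equiv} give, uniformly in $t$,
\[
\|f_{t}\|_{W^{k}(\Omega_{t})}\lesssim\|f_{t}\|_{m,k}\lesssim\|h\|_{m,k}\lesssim\|h\|_{W^{k}(\Omega)}\;.
\]
Extend $f_{t}$ by zero to $\Omega$. Along a sequence $t\to0$, these forms converge weakly in $L^{2}(\Omega)$ to a form $f$. On each relatively compact open subset of $\Omega$, the equation $\dbar f_{t}=0$ and the $W^{k}$ bound pass to the limit. Hence $\dbar f=0$ and $\|f\|_{W^{k}(\Omega)}\lesssim\|h\|_{W^{k}(\Omega)}$. If $g\in L^{2}_{(0,q)}(\Omega)$ is $\dbar$--closed, then
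\[
(f,g)_{\Omega}=\lim\,(f_{t},g)_{\Omega_{t}}=\lim\,(h,g)_{\Omega_{t}}=(h,g)_{\Omega}\;.
\]
So $f=P_{q}h$, and the estimate holds for $h$.

\smallskip

Now let $u\in W^{k}_{(0,q)}(\Omega)$ be arbitrary. By (C), there is a form $\gamma$ with coefficients in $W^{k+2}(\Omega)\cap W^{2}_{0}(\Omega)$ such that $\Delta^{2}\gamma=\Delta u$ and $\|\gamma\|_{W^{k+2}(\Omega)}\lesssim\|u\|_{W^{k}(\Omega)}$. Then $h=u-\Delta\gamma$ has harmonic coefficients, and
\[
u=h-4\,\dbar\vartheta\gamma-4\,\vartheta\dbar\gamma\;.
\]
The second term is $\dbar$--closed. The third is orthogonal to all $\dbar$--closed forms, because $\gamma$ is a limit in $W^{2}$ of compactly supported forms. Thus $P_{q}u=P_{q}h-4\,\dbar\vartheta\gamma$, and
\[
\|P_{q}u\|_{W^{k}(\Omega)}\lesssim\|h\|_{W^{k}(\Omega)}+\|\gamma\|_{W^{k+2}(\Omega)}\lesssim\|u\|_{W^{k}(\Omega)}\;.\qedhere
\]
\end{proof}

\end{document}
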